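# Rational dependence of CR mappings on their jets in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $M\subset\mathbb C^N$ be a smooth generic submanifold through a point $p$, and let $M'\subset\mathbb C^{N'}$ be a smooth real submanifold, or a real-analytic set, through a point $p'$. No relation between the dimensions is assumed. We study the set $\mathcal F$ of all formal holomorphic mappings $(\mathbb C^N,p)\to(\mathbb C^{N'},p')$ sending $M$ into $M'$. It contains the holomorphic mappings, and the Taylor series of the smooth CR mappings, from $(M,p)$ to $(M',p')$.

Suppose that $M$ is of finite type at $p$, in the sense of Kohn and Bloom–Graham. Baouendi, Ebenfelt and Rothschild [BER1] proved that if $M'$ is generic and finitely nondegenerate, then the CR submersive members of $\mathcal F$ depend rationally on their jets of a fixed order. We show that rational dependence holds without any hypothesis on the mappings, and that the only obstruction is a complex curve in the target.

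A *formal curve* in $M'$ through $p'$ is a nonconstant formal holomorphic mapping $(\mathbb C,0)\to(\mathbb C^{N'},p')$ sending $\mathbb C$ into $M'$. There is none if $M'$ is of finite D'Angelo type at $p'$, for instance if $M'$ is a strictly pseudoconvex hypersurface. We write $\mathcal J^K$ for the space of $K$-jets of mappings $(\mathbb C^N,p)\to(\mathbb C^{N'},p')$.

**Theorem 1.** *Assume that $M$ is of finite type at $p$ and that $M'$ contains no formal curve through $p'$. Then there exist an integer $K$, finitely many pairwise disjoint nonsingular sets*
$$Y_k=\{\Lambda\in X_k: P_k(\Lambda)\ne0\},$$
*where $X_k\subset\mathcal J^K$ is a complex algebraic variety and $P_k$ is a polynomial, and series*
$$\Psi^k(Z,\Lambda)=p'+\sum_{|\alpha|>0}\frac{c^k_\alpha(\Lambda)}{P_k(\Lambda)^{l^k_\alpha}}(Z-p)^\alpha,\tag{0.1}$$
*where the $c^k_\alpha$ are $\mathbb C^{N'}$-valued polynomials and the $l^k_\alpha$ are nonnegative integers, with the following property. For every $H\in\mathcal F$ the jet $j^K_pH$ lies in one of the sets $Y_k$, and*
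$$H(Z)=\Psi^k(Z,j^K_pH).\tag{0.2}$$
*If $M$ and $M'$ are real-analytic, then (0.1) converges uniformly near every point $(p,\Lambda_0)$ of $\mathbb C^N\times Y_k$.*

The first application settles the finite jet determination problem for $\mathcal F$ at points of finite type.

**Theorem 2.** *Let $M$ be of finite type at $p$. There is an integer $K$ such that the members of $\mathcal F$ are determined by their $K$-jets at $p$ if and only if $M'$ contains no formal curve through $p'$.*

In the real-analytic case the order is locally bounded with respect to both base points. This gives a boundary version of H. Cartan's uniqueness theorem in every codimension.

**Theorem 3.** *Let $M$ be a real-analytic generic submanifold, of finite type at each point, and let $M'$ be a real-analytic set containing no complex curve. For all compact sets $S\subset M$ and $S'\subset M'$ there is an integer $K$ such that, for $p\in S$ and $p'\in S'$, germs of holomorphic mappings $(M,p)\to(M',p')$ are determined by their $K$-jets at $p$.*

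*In particular, let $\Omega\subset\mathbb C^N$, $N\ge2$, and $\Omega'\subset\mathbb C^{N'}$ be bounded domains with smooth real-analytic boundaries. There is an integer $K=K(\Omega,\Omega')$ such that two proper holomorphic mappings $\Omega\to\Omega'$ coincide if they extend holomorphically near some $p\in\partial\Omega$ and have the same $K$-jet there.*

The next application describes the space of all mappings. Holomorphic germs carry their usual inductive limit topology.

**Theorem 4.** *Under the hypotheses of Theorem 1, $j^K_p$ is a bijection from $\mathcal F$ onto a finite disjoint union of sets $\Sigma_k$, each of which is a difference of two real algebraic varieties. If $M$ and $M'$ are real-analytic, then $j^K_p$ restricts to a homeomorphism over each $\Sigma_k$, and $\mathcal F$ has finitely many path components.*

Finally, we allow arbitrary targets. Call $H\in\mathcal F$ *rigid* if every formal mapping $E(Z,t)$ sending $M\times\mathbb C$ into $M'$, with $E(Z,0)=H(Z)$, is independent of $t$.

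**Theorem 5.** *Let $M$ be of finite type at $p$, and let $M'$ be arbitrary. The conclusions of Theorem 1 hold with $\mathcal F$ replaced by the set of its rigid members. A member of $\mathcal F$ that is not rigid is not determined by any of its jets.*

Thus all mappings that are determined by some finite jet are parametrized by their jets of a single order. Theorem 5 applies, for example, to all mappings with Jacobian not identically zero between generic submanifolds of $\mathbb C^N$ of equal dimension, provided that $M$ is holomorphically nondegenerate (Proposition 1.4).

The central step in the proofs is a zero estimate, Theorem 2.1.1. It says that a fixed differential expression in $H$ and $\bar H$ either vanishes identically on $M$ or vanishes at $p$ to an order bounded independently of the rigid mapping $H$. To prove it, we show that rigid mappings satisfy reflection identities of a fixed shape. These bound the number of times the expression takes a generic value along a line in a Segre variety, and hence bound its order of vanishing. The count is made over a non-Archimedean field, so that divergent series are allowed.

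We now recall earlier work. For biholomorphisms of Levi nondegenerate hypersurfaces, determination by $2$-jets goes back to E. Cartan, Tanaka, and Chern and Moser [CM]. Parametrizations under finite nondegeneracy assumptions are due to Zaitsev [Z], to [BER1], and to Lamel [La]. For degenerate submanifolds of equal dimension, finite determination was proved in [BMR], [LM2] and [J], and automorphisms were parametrized in [LM1] and [JL].

In positive codimension, Ebenfelt and Lamel [EL] obtained finite determination of embeddings at points of a dense open set depending on the mappings. Results valid at every point were proved by Mir and Zaitsev [MZ] for mappings into spheres, by Lamel and Mir [LM5] for mappings into Nash manifolds, and by Lamel, Mir and Rond [LMR] for mappings into Nash sets; see also the survey [LM6]. These are the results closest to Theorems 2 and 3. They cover $C^\infty$ CR mappings as well, but they rely on the algebraicity of the target. To our knowledge, Theorems 1–4 are new even for real-analytic strictly pseudoconvex hypersurfaces. In contrast with [BER1], we obtain no explicit value of $K$; no value depending only on the dimensions exists (§2.2).

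Several of our tools have precedents. The convergence of each individual formal mapping, which Theorem 1 contains, is a theorem of Lamel and Mir [LM3], [LM4]. Our §3.2 is a uniform version of their construction of deformations from the divergence rank, and Proposition 3.4.2 adapts their convergence criterion. Lemma 3.3.1 is a form of a finiteness theorem of Lipshitz [Li], proved here by the method of Denef and van den Dries [DD]. Rings of the kind used in §3.4 occur in the work of Rond [R].

From now on $p=0$ and $p'=0$, except in §5.

## §1. Formal submanifolds and rigid mappings

A bar over a power series conjugates its coefficients. Let $M$ be a formal generic submanifold of codimension $d$ in $\mathbb C^N$, such as the Taylor expansion of a smooth one (see [BER1, §1]), and put $n=N-d$. After a linear change of coordinates we write $Z=(z,w)$ and $\zeta=(\chi,\tau)$ in $\mathbb C^n\times\mathbb C^d$. The complexification $\mathcal M$ of $M$ is then given by either of the equivalent equations
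$$Z=\sigma(z,\zeta):=(z,Q(z,\zeta)),\qquad \zeta=\bar\sigma(\chi,Z).\tag{1.1}$$
Its ring of functions $\mathbb C[[\mathcal M]]$ is identified with both $\mathbb C[[z,\zeta]]$ and $\mathbb C[[Z,\chi]]$, and carries the conjugation $f(Z,\zeta)\mapsto\bar f(\zeta,Z)$.

We call the partial derivatives in these two coordinate systems the *coordinate fields*. They are restrictions of vector fields in $(Z,\zeta)$ whose coefficients are constants or derivatives of $Q$ or $\bar Q$. We write $L_j$ for $\partial/\partial\chi_j$ in the coordinates $(Z,\chi)$.

**Lemma 1.2.** *Let $\mathbf k$ be a field of characteristic zero. An element of $\operatorname{Frac}\mathbf k[[Z,\chi]]$ annihilated by all $\partial/\partial\chi_j$ belongs to $\operatorname{Frac}\mathbf k[[Z]]$.*

*Proof.* Let $a/b\neq0$ be such an element, and regard $a,b$ as series in $\chi$ over $\operatorname{Frac}\mathbf k[[Z]]$. The equations $b\chi_j\partial_{\chi_j}a=a\chi_j\partial_{\chi_j}b$ show that $a$ and $b$ have the same lowest monomial in the graded lexicographic order. Choose $c\in\operatorname{Frac}\mathbf k[[Z]]$ so that this monomial cancels in $a-cb$. The same argument, applied to $(a-cb)/b$, forces $a=cb$. ∎

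A *formal real variety* $M'$ in $\mathbb C^{N'}$ is given by a finite tuple $\rho'(W,\omega)$ of formal series without constant terms, satisfying $\rho'(W,\omega)=\bar\rho'(\omega,W)$. A formal mapping $H\in\mathbb C[[Z]]^{N'}$ with $H(0)=0$ *sends $M$ into $M'$* if $\rho'(H(Z),\bar H(\zeta))=0$ on $\mathcal M$. A *deformation* of $H$ is a series $E\in\mathbb C[[Z,t]]^{N'}$ such that $E(Z,0)=H(Z)$, $\partial_tE\ne0$, and
$$\rho'(E(Z,t),\bar E(\zeta,t'))=0\quad\text{in }\mathbb C[[\mathcal M]][[t,t']].\tag{1.3}$$
Thus $H$ is rigid if it has no deformation. When $M'$ is a real-analytic set, these notions do not depend on its defining equations, by Artin's approximation theorem.

**Proposition 1.4.** *Let $H$ send $M$ into $M'$.*

(a) *If $H$ is not rigid, then for every $k$ some other formal mapping of $M$ into $M'$ has the same $k$-jet.*

(b) *If $M'$ contains no formal curve through $0$, then $H$ is rigid.*

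(c) *Suppose that $N'=N$, that $M'$ is generic of codimension $d$, and that $M$ is holomorphically nondegenerate, i.e. no nonzero formal field $\sum a_j(Z)\partial/\partial Z_j$ is tangent to $\mathcal M$. If $\det H_Z\ne0$ in $\mathbb C[[Z]]$, then $H$ is rigid.*

*Proof.* Let $E$ be a deformation, and write $E=H+t^le(Z)+O(t^{l+1})$ with $e\ne0$.

(a) Take $E(Z,f(Z))$, where $f\neq0$ has order greater than $k$ and than the order of $e$.

(b) We construct a formal curve in $M'$. Since $M$ is generic, a generic real line in a real parametrization of $M$ gives a formal arc $\gamma(s)$ such that $(\gamma(s),\bar\gamma(s))$ lies in $\mathcal M$ and $e\circ\gamma\ne0$. Then $F(s,t)=E(\gamma(s),t)$ satisfies
$$\rho'(F(s,t),\bar F(s,t'))=0,\qquad\partial_tF\ne0.\tag{1.5}$$
Let $\mathfrak p\subset\mathbb C[[s,W]]$ be the prime ideal of series vanishing for $W=F(s,t)$, and let $\mathfrak p_0\subset\mathbb C[[W]]$ be its image under $s=0$. If $\mathfrak p_0$ had finite codimension, then $\mathbb C[[s,W]]/\mathfrak p$ would be finite over $\mathbb C[[s]]$. The components of $F$ would then be algebraic over $\mathbb C((s))$, giving $\partial_tF=0$. Hence some nonconstant formal curve $\eta(t)$ through $0$ annihilates $\mathfrak p_0$.

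By Hironaka's division theorem there is a set $B$ of exponents such that $\mathbb C[[\omega]]$ is the direct sum of $\bar{\mathfrak p}_0$ and the space of series supported in $B$. It follows that
$$\mathbb C[[s,\omega]]=\bar{\mathfrak p}\oplus\Big\{\sum_{\beta\in B}c_\beta(s)\omega^\beta\Big\}.\tag{1.6}$$
Indeed, a decomposition is found successively in powers of $s$. It is unique because $s\notin\bar{\mathfrak p}$, so that a nonzero element of the intersection could be divided by a power of $s$ and restricted to $s=0$.

Apply (1.6) to the coefficients of $\rho'$ as a series in $W$. This gives, componentwise,
$$\rho'(W,\omega)=\sum_\alpha W^\alpha q_\alpha(s,\omega)+\sum_{\beta\in B}c_\beta(s,W)\omega^\beta,\qquad q_\alpha\in\bar{\mathfrak p}.$$
Substitute $W=F(s,t)$ and expand in $t$. The coefficients on the left lie in $\bar{\mathfrak p}$ by (1.5). So do those of the first sum, since ideals are closed. By (1.6), every $c_\beta$ therefore lies in $\mathfrak p$. Setting $s=0$, $W=\eta(t)$ and $\omega=\bar\eta(t')$, we obtain $\rho'(\eta(t),\bar\eta(t'))=0$.

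(c) From (1.3) we get $\rho'_W(H,\bar H)e=0$ on $\mathcal M$. Write $\rho'(H,\bar H)=a\rho$, where $\rho=w-Q$. On $\mathcal M$ we have $\rho'_WH_Z=a\rho_Z$, so the matrix $a$ has generic rank $d$ there. The nonzero vector $X=\operatorname{adj}(H_Z)e$ satisfies $a\rho_ZX=0$ on $\mathcal M$. Hence it is tangent to $\mathcal M$, a contradiction. ∎

## §2. Zero estimates and parametrization for rigid mappings

### §2.1. Statement of the results

We shall need families of submanifolds. Let $A$ be a Noetherian $\mathbb C$-algebra with an antilinear involution, and let $Q\in A[[z,\zeta]]^d$ and $\rho'\in A[[W,\omega]]^{d'}$ have no constant terms. For a $\mathbb C$-algebra homomorphism $\varphi:A\to\mathbb C$, a superscript $\varphi$ means that $\varphi$ is applied to all coefficients.

Let $I$ be the set of pairs $i=(\varphi,H)$ such that:

- $\varphi$ commutes with conjugation;
- $Q^\varphi$ defines, as in (1.1), a formal generic submanifold $M_\varphi$ of finite type, and $\rho'^\varphi$ defines a formal real variety $M'_\varphi$;
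- $H$ is a rigid formal mapping of $M_\varphi$ into $M'_\varphi$.

The case of a single pair $M,M'$ is $A=\mathbb C$.

Let $\mathcal D$ be the polynomial ring over $A[[Z,\zeta,W,\omega]]$ in vector variables $W_\alpha,\omega_\alpha$, where $\alpha\in\mathbb Z_+^N\setminus\{0\}$. For $G\in\mathcal D$ and $i=(\varphi,H)$, put
$$G[i]=G^\varphi\big(Z,\zeta,H(Z),\bar H(\zeta),(\partial^\alpha H(Z)),(\partial^\alpha\bar H(\zeta))\big)\in\mathbb C[[\mathcal M_\varphi]].$$
Conjugation and the coordinate fields lift to $\mathcal D$, compatibly with all these evaluations.

**Theorem 2.1.1.** *For every $G\in\mathcal D$ there is an integer $\kappa$ such that, for each $i\in I$, either $G[i]=0$ or $G[i]$ vanishes to order at most $\kappa$ at the origin.*

**Corollary 2.1.2.** *There is an integer $K$ such that $H^1=H^2$ whenever $(\varphi,H^1),(\varphi,H^2)\in I$ and $j_0^KH^1=j_0^KH^2$.*

*Proof.* The mapping $(H^1,H^2)$ into $M'_\varphi\times M'_\varphi$ is rigid. Apply Theorem 2.1.1 to this family of targets and to the components of $W^1-W^2$. ∎

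**Theorem 2.1.3.** *Let $M$ be a formal generic submanifold of finite type and $M'$ a formal real variety. There exist $K$, $Y_k$ and $\Psi^k$ of the form described in Theorem 1 such that $j_0^K\Psi^k(\cdot,\Lambda)=\Lambda$ for $\Lambda\in Y_k$, and every rigid mapping of $M$ into $M'$ equals $\Psi^k(\cdot,\Lambda)$ for some $k$ and some $\Lambda\in Y_k$. If $Q$ and $\rho'$ are convergent, the series $\Psi^k$ converge as in Theorem 1.*

### §2.2. Sharpness of the hypotheses and conclusions

**Example 2.2.1.** Finite type on a dense subset of $M$ does not suffice. Let $M=M'\subset\mathbb C^4$ be given by
$$\operatorname{Im}w_1=|z_1|^2+|z_2|^2,\qquad \operatorname{Im}w_2=(\operatorname{Re}w_2)\tan|z_1|^2.$$
This submanifold contains no formal curve and is of finite type where $w_2\ne0$. The two self-mappings $(\sqrt k\,z,\,kw_1,\,\pm w_2^k)$ have the same $(k-1)$-jet at $0$.

**Example 2.2.2.** The mappings $(z,\pm z^k,w)$ send $\operatorname{Im}w=|z|^2+|z|^{2k}$ into $\operatorname{Im}w=|z_1|^2+|z_2|^2$. Hence $K$ cannot be bounded in terms of the dimensions, even for strictly pseudoconvex hypersurfaces.

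Now replace $z^k$, in both the source and the mappings, by a smooth extension of the function $\exp(-(-iw)^{-1/2})$ from $\operatorname{Im}w\ge0$. We get two distinct smooth CR mappings with the same Taylor series at $0$. So for smooth submanifolds, only the Taylor series can be determined by a jet.

**Example 2.2.3.** The partition in Theorem 4 is needed. The self-mappings $(\varepsilon z,\varepsilon^2w)/(1+rw)$ of $\operatorname{Im}w=|z|^2$, with $\varepsilon=r^{-K-1}$ and $r\to+\infty$, have $K$-jets tending to $0$. They do not converge as germs.

## §3. Tools

### §3.1. Segre mappings

Define $v^0=0$ and $v^{j+1}(z,x)=\sigma(z,\bar v^j(x))$, where $x$ denotes the variables of $v^j$. We use the following criterion [BER1, Theorem 3.1.9], in the coordinate-free form given in [BER2, §2]: *if $M$ is of finite type, then $v^j$ has generic rank $N$ for $j\ge d+1$.* Recall also that composition with a formal mapping is injective on formal series if its generic rank equals the dimension of its target.

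Define formal mappings $\Gamma^j=(Z^j,\zeta^j)$ into $\mathcal M$ by $\Gamma^0=0$ and
$$\begin{aligned}\Gamma^{j+1}(z,x)&=\big(\sigma(z,\zeta^j(x)),\ \zeta^j(x)\big)&&(j\text{ even}),\\ \Gamma^{j+1}(\chi,x)&=\big(Z^j(x),\ \bar\sigma(\chi,Z^j(x))\big)&&(j\text{ odd}).\end{aligned}\tag{3.1.1}$$
In the coordinates $(z,\zeta)$, respectively $(Z,\chi)$, the mapping $\Gamma^{j+1}$ is $(z,\bar v^j)$, respectively $(v^j,\chi)$. Hence, if $M$ is of finite type,
$$f\circ\Gamma^{d+2}\ne0\quad\text{for every nonzero }f\in\mathbb C[[\mathcal M]].\tag{3.1.2}$$

### §3.2. A reflection identity for rigid mappings

We keep the notation of §2.1 and fix an ultrafilter $\mathcal U$ on $I$. A statement holds for *almost all* $i$ if it holds on a member of $\mathcal U$.

Let $\mathcal O\subset A[[Z,\zeta,W,\omega]]$ be a subalgebra that contains the variables and the components of $Q$ and $\rho'$, and is stable under differentiation and conjugation. The main examples are the whole ring and, when the data converge, the ring of convergent series. Let $F_i$ be the fraction field of $\mathbb C[[\mathcal M_\varphi]]$.

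A family $(f_i)$ with $f_i\in F_i$ is *rational* if there are $G_1,G_2\in\mathcal D$, with coefficients in $\mathcal O$, such that $G_2[i]\ne0$ and $f_i=G_1[i]/G_2[i]$ for almost all $i$. Modulo equality for almost all $i$, the rational families form a field, which is stable under conjugation and under the coordinate fields. A *parameter* is a rational family with $f_i\in\operatorname{Frac}\mathbb C[[\zeta]]$ for almost all $i$.

Given a finite tuple of parameters $\Delta$ and a polynomial $\Phi\in\mathcal O[\lambda]$, we write
$$\Phi[i]=\Phi^\varphi(Z,\zeta,H(Z),\bar H(\zeta),\Delta_i(\zeta))\in F_i.$$
We call $\Phi$, together with $\Delta$, a *relation* if $\Phi[i]=0$ for almost all $i$. By concatenation, finitely many relations can always be given the same tuple $\Delta$.

**Theorem 3.2.1.** *There are relations $\Theta=(\Theta_1,\dots,\Theta_{N'})$ such that $(\det\Theta_W)[i]\ne0$ for almost all $i$.*

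*Proof.* Let $r\geq 0$ be the largest integer for which there are relations $\Theta=(\Theta_1,\dots,\Theta_r)$ such that some $r\times r$ minor $J$ of $\Theta_W$ is not a relation. For $r=0$ we put $J=1$. Then $J[i]\ne0$ for almost all $i$. We assume $r<N'$ and construct a deformation of almost every $H$, contrary to rigidity.

We may suppose that $J$ is the minor in $W_1,\dots,W_r$. Consider the vector field
$$X\Phi=\det\frac{\partial(\Theta_1,\dots,\Theta_r,\Phi)}{\partial(W_1,\dots,W_{r+1})}=\sum_{k=1}^{r+1}a_k(Z,\zeta,W,\omega,\lambda)\frac{\partial\Phi}{\partial W_k},\qquad a_{r+1}=J.$$
By the maximality of $r$, the field $X$ takes relations to relations.

*Step 1. All relations vanish along the flow.* Put
$$D_i(t)=H+\sum_{l\ge1}d_{i,l}t^l\in F_i[[t]]^{N'},\qquad d_{i,l}=\frac1{l!}\big((J^{-1}X)^lW\big)[i].\tag{3.2.2}$$
This is the formal integral curve of $J^{-1}X$ starting at $H$. Its $(r+1)$-st component is $H_{r+1}+t$, and its later components are those of $H$. For each $l$ the family $(d_{i,l})$ is rational.

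Let $\Phi\{t\}\in F_i[[t]]$ be defined as $\Phi[i]$ was, but with $W=D_i(t)$, by Taylor expansion about $W=H$. Then $J\{t\}$ is a unit, and $(X\Phi)\{t\}=J\{t\}\,\partial_t(\Phi\{t\})$. So $\Phi\{t\}=0$ if $(X^l\Phi)[i]=0$ for all $l\geq0$.

If $\Phi$ is a relation, so is each $X^l\Phi$. In the Noetherian ring $A[[Z,\zeta,W,\omega]][\lambda]$, the ideal generated by all the $X^l\Phi$ is generated by finitely many of them. Hence they all vanish on one member of $\mathcal U$, and
$$\Phi\{t\}=0\quad\text{for almost all }i,\text{ for every relation }\Phi.\tag{3.2.3}$$

*Step 2. The curve depends only on $Z$.* Let $\Phi^{(j)}$ be obtained by applying $L_j$ to $\Phi(Z,\zeta,W,\bar H(\zeta),\Delta(\zeta))$ with $W$ held fixed, the first derivatives of $\bar H$ and $\Delta$ being taken as new parameters. Since $L_jH=0$, we have $\Phi^{(j)}[i]=L_j(\Phi[i])$. So $\Phi^{(j)}$ is a relation whenever $\Phi$ is.

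Applying $L_j$ to $\Theta\{t\}=0$ gives
$$\Theta^{(j)}\{t\}+\Theta_W\{t\}\,L_jD_i(t)=0.$$
The first term vanishes by (3.2.3). Only the first $r$ components of $L_jD_i$ can be nonzero, and $J\{t\}$ is a unit. Thus $L_jD_i=0$ for almost all $i$. By Lemma 1.2, all the $d_{i,l}$ then have components in $\operatorname{Frac}\mathbb C[[Z]]$. In particular, the components of the conjugate families $(\bar d_{i,l})$ are parameters.

*Step 3. The curve lies in the target.* The components of $\rho'$ are relations, so $\rho'(D_i(t),\bar H)=0$ for almost all $i$. By conjugation, $\rho'(H,\bar D_i(t'))=0$. Therefore the coefficient of $t'^l$ in
$$\rho'(W,\ \omega+\lambda^1t'+\lambda^2t'^2+\cdots),$$
with the parameters $\lambda^m=\bar d_{i,m}$ for $m\le l$, is a tuple of relations. By (3.2.3), for each fixed $l$, the coefficient of $t'^l$ in $\rho'(D_i(t),\bar D_i(t'))$ vanishes for almost all $i$.

To treat all $l$ at once, consider in the Noetherian ring $A[[Z,\zeta,W,\omega,W',\omega']][\lambda,\lambda^*]$ the vector fields
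$$X'=\sum a_k(Z,\zeta,W',\omega,\lambda)\frac\partial{\partial W'_k},\qquad X''=\sum\bar a_k(\zeta,Z,\omega',W,\lambda^*)\frac\partial{\partial\omega'_k}.$$
Substitute
$$(W,\omega,\lambda,\lambda^*,W',\omega')=\big(H,\bar H,\Delta_i(\zeta),\bar\Delta_i(Z),D_i(t),\bar D_i(t')\big).$$
Then $X'$ acts as $J\{t\}\partial_t$, and $X''$ acts as the conjugate operator in $t'$.

Finitely many of the series $X'^kX''^l\rho'(W',\omega')$ generate the same ideal as all of them. By what we have just shown, these generators vanish at $t=t'=0$ after the substitution, for almost all $i$. Hence all of the series do, and
$$\rho'(D_i(t),\bar D_i(t'))=0\quad\text{for almost all }i.\tag{3.2.4}$$

*Step 4. Removal of denominators.* Fix an $i$ for which Step 2 and (3.2.4) hold. By induction, $(J^{-1}X)^lW=R_l/J^{2l-1}$, where the degree of $R_l\in\mathcal O[\lambda]^{N'}$ in $\lambda$ is $O(l)$. So there is a nonzero $g\in\mathbb C[[Z,\chi]]$ such that $g^ld_{i,l}$ is a power series for every $l$.

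Let $\delta(Z)\chi^\beta$ be the lowest term of $g$ as a series in $\chi$, in the graded lexicographic order. The coefficient of $\chi^{l\beta}$ in $g^ld_{i,l}$ is $\delta^ld_{i,l}$, which is therefore a power series in $Z$. By (3.2.4), $E(Z,t)=D_i(\delta(Z)t)$ satisfies (1.3). Its $(r+1)$-st component is $H_{r+1}+\delta t$, so it is a deformation of $H$. ∎

### §3.3. Bounds for the number of solutions

Let $\mathbb K$ be the completion of an algebraic closure of $\mathbb C((s))$. It is algebraically closed. Let $\mathbb O=\{|c|\le1\}$ be its valuation ring.

By an *adic ring* we mean a Noetherian $\mathbb C$-algebra $R$ that is complete with respect to an ideal $\mathfrak a$. A *point* of $R$ is a homomorphism $\psi:R\to\mathbb O$ with $|\psi(a)|<1$ for $a\in\mathfrak a$. Points are continuous, because $\mathfrak a$ is finitely generated.

Let $R\langle x\rangle$, with $x=(x_1,\dots,x_m)$, be the ring of series whose coefficients tend to $0$. A point $\psi$ maps it into the Tate algebra $\mathbb K\langle x\rangle$, whose elements are functions on $\mathbb O^m$.

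**Lemma 3.3.1.** *Let $\mathcal E$ be a finite Boolean combination of equations $f=0$ with $f\in R\langle x\rangle$. There is an integer $b$ such that, for every point $\psi$, the solution set $\mathcal E^\psi\subset\mathbb O^m$ is infinite or has at most $b$ elements.*

*In particular, for $f\in R\langle x\rangle^m$, the number of solutions of $f^\psi=0$, $\det f^\psi_x\ne0$ is bounded independently of $\psi$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. We may divide the points into finitely many classes and, for each class, pass to another adic ring to which its points extend.

Let $f=\sum a_\alpha x^\alpha$ occur in $\mathcal E$. Apply the Artin–Rees lemma to the ideal generated by the $a_\alpha$. It gives a finite set $S$ of exponents such that $a_\alpha=\sum_{\beta\in S}b_{\alpha\beta}a_\beta$ for $\alpha\notin S$, where the $b_{\alpha\beta}$ lie in $\mathfrak a$ and tend to $0$. Thus
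$$f=\sum_{\beta\in S}a_\beta(x^\beta+g_\beta),$$
where $g_\beta\in R\langle x\rangle$ has coefficients in $\mathfrak a$.

If $\psi(a_\beta)=0$ for all $\beta\in S$, the equation holds identically and can be removed. Otherwise, let $\beta$ be the lexicographically largest element of $S$ for which $|\psi(a_\beta)|$ is maximal. Adjoin variables $u_\gamma$, $\gamma\in S\setminus\{\beta\}$, to $R$, add those with $\gamma>\beta$ to $\mathfrak a$, and complete. Extend $\psi$ by $u_\gamma\mapsto\psi(a_\gamma)/\psi(a_\beta)$. Without changing the zeros of $f^\psi$, we may replace $f$ by
$$x^\beta+g_\beta+\sum_{\gamma\ne\beta}u_\gamma(x^\gamma+g_\gamma).$$
Modulo $\mathfrak a$, this is a polynomial with lexicographically leading term $x^\beta$.

Do this for each $f$. Then substitute $x_j+x_m^{q^{m-j}}$ for $x_j$, $j<m$, with $q$ large. This is a bijection of $\mathbb O^m$, and it makes each $f$ congruent modulo $\mathfrak a$ to a monic polynomial in $x_m$. By Weierstrass preparation in $R\langle x\rangle$, we may assume that each $f$ is a monic polynomial in $x_m$ over $R\langle x_1,\dots,x_{m-1}\rangle$.

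Over a point of $\mathbb O^{m-1}$, all roots of these polynomials lie in $\mathbb O$. The set of $x_m\in\mathbb K$ satisfying $\mathcal E^\psi$ either consists of such roots or is cofinite. So it meets $\mathbb O$ whenever it is nonempty. By quantifier elimination for algebraically closed fields, the projection of $\mathcal E^\psi$ to $\mathbb O^{m-1}$ is given by a Boolean combination of equations in $R\langle x_1,\dots,x_{m-1}\rangle$ that is independent of $\psi$. The cardinality of a finite fiber is at most the sum of the degrees. This completes the induction.

For the last assertion, each nondegenerate solution defines a minimal prime over $(f^\psi)$ in the Noetherian ring $\mathbb K\langle x\rangle$. So there are only finitely many, and the first assertion applies. ∎

The next proposition turns this count into a bound for orders of vanishing. The Jacobian $J$ is allowed to vanish identically for $\zeta=\zeta(x)$.

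**Proposition 3.3.2.** *Let $A$ be a Noetherian $\mathbb C$-algebra, let $\Theta_1,\dots,\Theta_{N'},P\in A[[z,y,W]][\mu]$, let $J=\det\Theta_W$, and let $e\ge0$ be an integer. There is an integer $b$ with the following property.*

*Let $\varphi:A\to\mathbb C$ be a homomorphism, and let $y(\zeta)$, $\mu(\zeta)$, $h(z,\zeta)$, $g(z,\zeta)$ be complex formal series with $y(0)=0$ and $h(0)=0$. Suppose that after applying $\varphi$ and substituting $y=y(\zeta)$, $\mu=\mu(\zeta)$, $W=h$, we have*
$$\Theta=0,\qquad J\ne0,\qquad J^eg=P\qquad\text{in }\mathbb C[[z,\zeta]].$$
*If $(z(x),\zeta(x))$ is a formal mapping vanishing at $0$, and $g(z,\zeta(x))\ne0$ in $\mathbb C[[z,x]]$, then $(\partial_z^\beta g)(z(x),\zeta(x))\ne0$ for some $|\beta|\le b$.*

*Proof.* Consider the following square system in the unknowns $(u,U)\in\mathbb O\times\mathbb O^{N'}$:
$$\Theta(z+s\xi u,y,sU,\mu)=0,\qquad(P-cJ^e)(z+s\xi u,y,sU,\mu)=0.\tag{3.3.3}$$
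It is defined over the adic ring $A[\xi,\mu,c][[s,z,y]]$, with $\mathfrak a=(s,z,y)$. Let $b$ be the bound for its nondegenerate solutions given by Lemma 3.3.1.

A complex formal series can be evaluated at points with coordinates in $s\mathbb O$. Its values lie in $\mathbb O$, and in $s\mathbb O$ if it has no constant term. A nonzero series does not vanish on any nonempty open set of such points.

Let $\nu$ be the least $|\beta|$ with $(\partial^\beta_zg)(z(x),\zeta(x))\ne0$. It is finite by Taylor's formula, and we may assume $\nu\geq1$. Evaluating $(z(x),\zeta(x))$ at a suitable point, we find $(z^0,\zeta^0)$ and a vector $\xi\in\mathbb C^n$ such that
$$\gamma_0(u)=g(z^0+s\xi u,\zeta^0)\in\mathbb K\langle u\rangle$$
has a zero of order exactly $\nu$ at $u=0$. So $\gamma_0$ has $\nu'\ge\nu$ zeros in $\mathbb O$, counted with multiplicity. By Weierstrass preparation, this number is unchanged by perturbations whose Gauss norm is less than $\|\gamma_0\|$.

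Choose $(z^1,\zeta^1)$ with $J(z^1,\zeta^1)\ne0$, so close to $(z^0,\zeta^0)$ that $\gamma(u)=g(z^1+s\xi u,\zeta^1)$ satisfies $\|\gamma-\gamma_0\|<\|\gamma_0\|$. The nonzero functions $\gamma'(u)$ and $J(z^1+s\xi u,\zeta^1)$ have finitely many zeros in $\mathbb O$. Choose $c$ with $|c|<\|\gamma_0\|\le 1$, different from the values of $\gamma$ at these zeros. Then $\gamma(u)=c$ has $\nu'$ distinct roots in $\mathbb O$.

Each root $u$, together with $U=h(z^1+s\xi u,\zeta^1)/s$, solves (3.3.3) at the point given by $\varphi$, $\xi$, $\mu(\zeta^1)$, $c$, $s$, $z^1$ and $y(\zeta^1)$. Along the curve $u\mapsto(u,U)$, the first equations vanish identically and the last expression equals $J^e(\gamma-c)$. The Jacobian of (3.3.3) at each of these solutions is therefore $\pm s^{N'}J^{e+1}\gamma'(u)\ne0$. Hence $\nu\le\nu'\le b$. ∎

### §3.4. Series with coefficients in a finitely generated algebra

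Let $\mathbf k$ be a field containing $\mathbb C$. For a finitely generated $\mathbb C$-subalgebra $B\subset\mathbf k$, let $V(B)$ be the corresponding complex affine variety.

In the *formal case*, let $\mathcal W(x)\subset\mathbf k[[x]]$ be the union of the rings $B[[x]]$. In the *convergent case*, let $\mathcal W(x)$ consist of the series $\sum f_\alpha x^\alpha$ which, for some $B$, belong to $B[[x]]$ and satisfy
$$\sup_S|f_\alpha|\le C_S^{|\alpha|+1}\quad\text{for every compact }S\subset V(B).\tag{3.4.1}$$
This condition persists when $B$ is enlarged.

We use the following theorem of Denef and Lipshitz [DL, §1]. *Let $\mathbf k$ have characteristic zero. Consider a system of algebras $\mathbf k[x]\subset\mathcal W(x)\subset\mathbf k[[x]]$ that is stable under permutation of the variables, satisfies $\mathcal W(x,y)\cap\mathbf k[[x]]=\mathcal W(x)$, and is stable under inversion of formal units and under Weierstrass division. Then its rings are Noetherian, and it is stable under composition. Moreover, every formal solution $y(x)$, $y(0)=0$, of equations in $\mathcal W(x,y)$ can be approximated to any order by solutions in $\mathcal W(x)$.*

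Both of our systems satisfy these hypotheses, and both are stable under differentiation. Only inversion and division require comment, and inversion is division by a series regular of order $0$.

Let $f$ be regular of order $e$ in $x_m$. After adjoining to $B$ the inverse of one coefficient, we may assume $f=x_m^e+f_1$ with $f_1\in(x_1,\dots,x_{m-1},x_m^{e+1})$. Formal division by $f$ then takes place in $B[[x]]$. In the convergent case, given $S$, choose a small polyradius $r$ such that $\|f_1\|<r_m^e/2$ in the norm $\|g\|=\sum\sup_S|g_\alpha|r^\alpha$. The usual contraction argument then gives (3.4.1) for the quotient and the remainder.

**Proposition 3.4.2.** *Let $M$ be of finite type, with $Q$ convergent in the convergent case. Let $H\in\mathbf k[[Z]]^{N'}$ and $\Delta\in\mathbf k[[\zeta]]^a$ have no constant terms, and put $h=H\circ\sigma$. Suppose that $\theta\in\mathcal W(z,\zeta,W,\lambda)^{N'}$ satisfies*
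$$\theta(z,\zeta,h,\Delta)=0,\qquad\det\theta_W(z,\zeta,h,\Delta)\ne0.$$
*Then $H\in\mathcal W(Z)^{N'}$.*

*Proof.* We first prove, for even $j$, that
$$(\partial^\alpha H)\circ v^j\ \text{ has components in }\mathcal W\text{ for all }\alpha.\tag{3.4.3}$$
This is clear for $j=0$. Assume it for $j$. Write $x=(\chi,x')$, put $\zeta(x)=\bar\sigma(\chi,v^j(x'))$, and let $z(x)$ consist of the first $n$ components of $v^j(x')$. By (1.1),
$$\sigma(z(x),\zeta(x))=v^j(x'),\qquad\sigma(z,\zeta(x))=v^{j+2}(z,x).$$

Introduce variables $\eta\in\mathbb C^n$ and $\varepsilon\in\mathbb C^N$, and put
$$g=h(z(x)+\eta,\zeta(x)+\varepsilon),\qquad\delta=\Delta(\zeta(x)+\varepsilon),$$
$$\vartheta(W,\lambda)=\theta(z(x)+\eta,\zeta(x)+\varepsilon,W,\lambda).$$
Then $\vartheta(g,\delta)=0$, and $\det\vartheta_W(g,\delta)$ has a finite order $o$ in $(x,\eta,\varepsilon)$. By (3.4.3), the coefficients of $g$ as a series in $(\eta,\varepsilon)$ lie in $\mathcal W(x)$. Note that $\delta$ does not depend on $\eta$.

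Fix $\ell>o$, and consider the congruence
$$\vartheta(g,\tilde\delta)\equiv0\mod(\varepsilon)^\ell\tag{3.4.4}$$
for an unknown $\tilde\delta=\sum_{|\beta|<\ell}\tilde\delta_\beta(x)\varepsilon^\beta$. Expansion in $(\eta,\varepsilon)$ turns it into countably many equations of class $\mathcal W$ in $x$ and the $\tilde\delta_\beta$. The unknowns with $\beta\ne0$ enter polynomially, so their constant terms may be subtracted. By Noetherianity, finitely many of the equations suffice. The truncation of $\delta$ is a formal solution. Hence there is a solution with coefficients in $\mathcal W(x)$ such that $\tilde\delta\equiv\delta$ modulo $(x,\varepsilon)^\ell$.

With this $\tilde\delta$ fixed, consider the congruence $\vartheta(\tilde g,\tilde\delta)\equiv0$ modulo $(\varepsilon)^\ell$, for an unknown $\tilde g=\sum_{|\beta|<\ell}\tilde g_\beta(x,\eta)\varepsilon^\beta$. By (3.4.4), the truncation of $g$ is a formal solution. A second approximation gives a solution with coefficients in $\mathcal W(x,\eta)$ such that $\tilde g\equiv g$ modulo $(x,\eta,\varepsilon)^\ell$.

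Subtracting the two congruences, we obtain
$$T(\tilde g-g)\equiv0\mod(\varepsilon)^\ell,$$
where the matrix $T$ is congruent to $\vartheta_W(g,\delta)$ modulo $(x,\eta,\varepsilon)^\ell$. Thus $\det T$ has order $o$, and its order in $\varepsilon$ is at most $o$. By Cramer's rule, $\tilde g\equiv g$ modulo $(\varepsilon)^{\ell-o}$.

Since $\ell$ is arbitrary, all coefficients of $g$ as a series in $\varepsilon$ lie in $\mathcal W(x,\eta)$. Putting $\eta=z-z(x)$, we see that all derivatives of $h$, evaluated at $(z,\zeta(x))$, are of class $\mathcal W$. Each $(\partial^\alpha H)\circ\sigma$ is obtained from $h$ by applying coordinate fields. So (3.4.3) holds for $j+2$.

We now have $H\circ v\in B[[x]]^{N'}$ for some $B$ and some $v=v^j$ of generic rank $N$. Let $\pi:\mathbf k\to\mathbb C$ be a $\mathbb C$-linear form vanishing on $B$, applied to series coefficientwise. Since $v$ has complex coefficients, $\pi(H)\circ v=\pi(H\circ v)=0$. Hence $\pi(H)=0$ for every such $\pi$, and $H\in B[[Z]]^{N'}$. This settles the formal case.

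In the convergent case, invert an element of $B$ so that $V(B)$ is nonsingular, and let $y$ be local coordinates centered at any of its points. Expand the coefficients of $H$ in $y$. The resulting series $H(Z,y)$ becomes convergent after composition with $(x,y)\mapsto(v(x),y)$.

By [EH], a formal series converges if its composition with a convergent mapping converges, provided that the generic rank of the mapping equals the dimension of its target. So $H(Z,y)$ converges. This gives (3.4.1) near each point of $V(B)$, and hence on compact sets. ∎

## §4. Proofs of the theorems

### §4.1. Proof of Theorem 2.1.1

Suppose that the theorem fails for $G$. Choose an ultrafilter on $I$ containing all the sets
$$\{i:\ k<\operatorname{ord}G[i]<\infty\},\qquad k=1,2,\dots.\tag{4.1.1}$$
Take $\Theta$ and $\Delta$ from Theorem 3.2.1, and let $I_0$ be a member of the ultrafilter on which $\Theta[i]=0$, $(\det\Theta_W)[i]\ne0$ and $G[i]\ne0$. We homogenize $\Theta$ in $\lambda$, and substitute a common denominator of the components of $\Delta_i$ for the new variable. We may thus assume that $\Delta_i$ consists of power series in $\zeta$; the rationality of $\Delta$ is not needed in this proof. Put $J=\det\Theta_W$.

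We claim that for each $G'\in\mathcal D$ there are an integer $e$ and a polynomial $P\in A[[Z,\zeta,W,\omega]][\mu]$ such that
$$J[i]^e\,G'[i]=P^\varphi(Z,\zeta,H(Z),\bar H(\zeta),\mu_i(\zeta)),\qquad i\in I_0,\tag{4.1.2}$$
where $\mu_i$ consists of $\Delta_i$ and a fixed finite list of derivatives of $\Delta_i$ and $\bar H$.

Indeed, apply a coordinate field to $\Theta[i]=0$. By Cramer's rule, the resulting derivative of $H$ has the form $P/J$. Hence the ring of expressions $P/J^e$ is stable under the coordinate fields, and so contains all $\partial^\alpha H$. This proves the claim.

Substitute $Z=\sigma(z,\zeta)$ in (4.1.2), and put $y(\zeta)=(\zeta,\bar H(\zeta))$ and $h=H\circ\sigma$. Then Proposition 3.3.2 applies to $g=G'[i]$, with a bound $b(G')$ independent of $i\in I_0$.

Let $\nu_j(i)$ be the least order of a derivative of $G[i]$ on $\mathcal M_\varphi$ whose composition with $\Gamma^j$ is nonzero. It does not depend on the coordinates used on $\mathcal M_\varphi$. We have $\nu_0(i)=\operatorname{ord}G[i]$, and $\nu_{d+2}(i)=0$ by (3.1.2). We show by descending induction that each $\nu_j$ is bounded on $I_0$.

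Suppose that $\nu_{j+1}\le k$ on $I_0$ and that $j$ is even. The derivatives $\partial^\alpha_{z,\zeta}(G[i])$ with $|\alpha|\le k$ have the form $G_\alpha[i]$, for finitely many $G_\alpha\in\mathcal D$. By (3.1.1), for each $i\in I_0$ one of them, say $g$, satisfies $g(z,\zeta^j(x))\ne0$. Apply Proposition 3.3.2 with $(z(x),\zeta(x))=\Gamma^j(x)$. It gives
$$\nu_j(i)\le k+\max_{|\alpha|\le k}b(G_\alpha).$$
For odd $j$, the same argument applies after conjugation, which preserves $\mathcal D$ and interchanges the two formulas in (3.1.1).

Thus $\operatorname{ord}G[i]$ is bounded on $I_0$. This is impossible, since $I_0$ meets all the sets (4.1.1). ∎

### §4.2. Proof of Theorem 2.1.3

Here $A=\mathbb C$, and $I$ is the set of rigid mappings. We write $H_i$ for the mapping with index $i$. If $Q$ and $\rho'$ converge, we take $\mathcal O=\mathbb C\{Z,\zeta,W,\omega\}$ in §3.2 and use the convergent case of §3.4. Otherwise we use formal series throughout.

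*Step 1. Passage to a limit mapping.* Fix an ultrafilter $\mathcal U$ on $I$, and let $\mathbf k=\mathbb C^I/\mathcal U$ be the ultrapower of $\mathbb C$. A family $(f_i)$ of complex power series defines, coefficient by coefficient, a series $f^*$ over $\mathbf k$. This operation commutes with sums, products, derivatives and composition.

If $G\in\mathcal D$ and $G[i]\ne0$ for almost all $i$, then Theorem 2.1.1 shows that one fixed coefficient of $G[i]$ is nonzero for almost all $i$. Hence the associated series over $\mathbf k$ is nonzero. The operation $*$ therefore extends to a homomorphism from the field of rational families to $\operatorname{Frac}\mathbf k[[z,\zeta]]$, commuting with derivatives. By Lemma 1.2, it takes parameters into $\operatorname{Frac}\mathbf k[[\zeta]]$.

Apply this homomorphism to the conclusion of Theorem 3.2.1. We get $\Theta=0$ and $\det\Theta_W\ne0$ at
$$\big(\sigma(z,\zeta),\ \zeta,\ H^*\circ\sigma,\ \bar H^*(\zeta),\ \Delta^*(\zeta)\big).$$
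Homogenize in $\lambda$ to clear the denominators of $\Delta^*$. Then translate $\lambda$ by the constant terms, which are finitely many elements of $\mathbf k$, and include $\omega$ among the variables $\lambda$. The hypotheses of Proposition 3.4.2 now hold, so $H^*\in\mathcal W(Z)^{N'}$.

*Step 2. Almost all mappings belong to one algebraic family.* Let $B=\mathbb C[b^*]$, with $b^*\in\mathbf k^m$, be an algebra associated with $H^*$ as in the definition of $\mathcal W$. Write $H^*=\Psi(Z,b^*)$, where $\Psi\in\mathbb C[y][[Z]]^{N'}$ and $\Psi(0,y)=0$. Represent $b^*$ by points $b_i\in\mathbb C^m$.

The ideal of $V(B)\subset\mathbb C^m$ is finitely generated, so $b_i\in V(B)$ for almost all $i$. For each $k$, the series $H_i-\Psi(\cdot,b_i)$ vanishes to order greater than $k$ for almost all $i$.

Now apply Theorem 2.1.1 once more, with $A=\mathbb C[y,\bar y]$, the constant family $M,M'$, and the components of $G=W-\Psi(Z,y)$. It shows that the nonzero series $H_i-\Psi(\cdot,b_i)$ have bounded order. Therefore
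$$H_i=\Psi(\cdot,b_i)\quad\text{for almost all }i.\tag{4.2.1}$$

Thus every ultrafilter on $I$ contains a set of mappings belonging to one family $\Psi(\cdot,b)$, $b\in V(B)$. Finitely many such sets cover $I$, for otherwise their complements would all belong to one ultrafilter.

Taking a disjoint union, we obtain an affine variety $V$ and a series $\Psi=\sum\Psi_\alpha(b)Z^\alpha$, with coefficients regular on $V$, such that every rigid mapping is $\Psi(\cdot,b)$ for some $b\in V$. In the convergent case, $\Psi$ satisfies (3.4.1) on $V$.

*Step 3. Replacing the parameters by jets.* On $V\times V$, the ideal generated by the components of all $\Psi_\alpha(b)-\Psi_\alpha(b')$ is generated by those with $|\alpha|\le K$, for some $K$. Define $\pi:V\to\mathcal J^K$ by $\pi(b)=j^K_0\Psi(\cdot,b)$. Then $\Psi_\alpha=\psi_\alpha\circ\pi$ for unique functions $\psi_\alpha$ on $\pi(V)$.

Let $X\subset\mathcal J^K$ be a nonempty algebraic set in which $\pi(V)\cap X$ is Zariski dense, and let $X'$ be an irreducible component of $X$. Some component of $\pi^{-1}(X')$ dominates $X'$. By generic smoothness and Chevalley's theorem, there is a polynomial $P$ such that $Y=X\cap\{P\ne0\}$ is nonempty and nonsingular, lies in $X'\cap\pi(V)$, and admits local holomorphic sections of $\pi$ near each of its points.

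All the $\psi_\alpha$ are therefore holomorphic on $Y$. In the convergent case they satisfy (3.4.1) on compact subsets of $Y$. Their graphs are constructible and closed over $Y$, hence algebraic. By Zariski's main theorem, each $\psi_\alpha$ is regular on $Y$, and so has the form $c_\alpha/P^{l_\alpha}$.

Start with $X$ equal to the Zariski closure of $\pi(V)$. Repeat the construction with $X$ replaced by the Zariski closure of $\pi(V)\cap X\cap\{P=0\}$. By Noetherianity the process ends. It partitions $\pi(V)$ into the required sets $Y_k$, and on each of them we put $\Psi^k=\sum\psi_\alpha Z^\alpha$. ∎

### §4.3. Proofs of Theorems 1, 2, 4 and 5

Theorem 5 follows from Theorem 2.1.3 and Proposition 1.4(a). Theorem 1 follows from Theorem 2.1.3 and Proposition 1.4(b).

Since the sets $Y_k$ are disjoint, Theorem 1 gives the sufficiency in Theorem 2. Conversely, if $\eta$ is a formal curve in $M'$, then $E(Z,t)=\eta(t)$ is a deformation of the constant mapping, and Proposition 1.4(a) applies.

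For Theorem 4, let $\Sigma_k$ be the set of $\Lambda\in Y_k$ for which $\Psi^k(\cdot,\Lambda)$ sends $M$ into $M'$. After clearing denominators, this condition is a system of polynomial equations in $\Lambda$ and $\bar\Lambda$. So $\Sigma_k$ is a difference of real algebraic varieties.

By Theorem 2.1.3, $j^K_0$ is a bijection from $\mathcal F$ onto $\bigcup\Sigma_k$, and its inverse on $\Sigma_k$ is $\Lambda\mapsto\Psi^k(\cdot,\Lambda)$. In the real-analytic case $j_0^K$ is continuous, and this inverse is continuous by the convergence of (0.1). Finally, each $\Sigma_k$ is semialgebraic and so has finitely many path components. ∎

## §5. Uniformity with respect to the base points

*Proof of Theorem 3.* By compactness, it suffices to find $K$ for $(p,p')$ near a given point of $M\times M'$, which we take to be the origin. Near it, let $M$ be given by $w=Q_0(z,\bar Z)$ and $M'$ by $\rho'_0(W,\bar W)=0$.

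Let $A$ be the ring of germs of holomorphic functions of $(p,q,p',q')\in\mathbb C^{2N+2N'}$ along a small closed polydisc centered at $0$, with equal radii. It is Noetherian by Frisch's theorem [F], and carries the involution
$$\bar a(p,q,p',q')=\overline{a(\bar q,\bar p,\bar q',\bar p')}.$$
Write $p_z$ for the first $n$ coordinates of $p$. Taylor expansion defines the following series with coefficients in $A$:
$$Q=Q_0(p_z+z,q+\zeta)-Q_0(p_z,q),\qquad\rho'=\rho'_0(p'+W,q'+\omega)-\rho_0'(p',q').$$

For $p\in M$ and $p'\in M'$ near $0$, let $\varphi$ be evaluation at $(p,\bar p,p',\bar p')$. It commutes with conjugation, and $M_\varphi$, $M'_\varphi$ are the germs $(M,p)$, $(M',p')$ translated to the origin.

By Milman's theorem [M], a real-analytic set containing a formal curve contains a complex curve. So all the mappings in question are rigid, by Proposition 1.4(b). Corollary 2.1.2 now gives the first assertion.

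A compact real-analytic subset of complex Euclidean space contains no complex curve [DF]. This applies to $\partial\Omega'$. It also applies to $\partial\Omega$, which is therefore of finite type at every point. The second assertion follows from the first, with $S=\partial\Omega$ and $S'=\partial\Omega'$, and the identity theorem. ∎

**Remark 5.1.** If $M'$ is an arbitrary real-analytic set, the same proof gives the first assertion of Theorem 3 for pairs of rigid mappings.
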